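\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Lb}{\underline{L}}
\newcommand{\Cb}{\underline{C}}
\newcommand{\chb}{\underline{\chi}}
\newcommand{\thb}{\underline{\theta}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hor}{\mathscr{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\title{\textbf{Formation of Extremal Black Holes and Black Rings\\ in Higher-Dimensional Vacuum Gravity}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the third law of black hole mechanics fails for the Einstein vacuum equations in every dimension $D\geq5$. More generally, compact vacuum data with untrapped boundary can be glued smoothly to any stationary vacuum black hole, non-extremal or extremal and rotating, whose horizon has the topology of that boundary and a larger area. Extremal Myers-Perry black holes, black rings and extremal Kaluza-Klein black holes thus form in finite time from data without trapped surfaces. The proof treats a gravitational wave running along the extremal horizon as a charged Klein-Gordon field, whose charge turns out always to dominate its mass.
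\end{abstract}

\section{Introduction}

A stationary black hole is a candidate for the end state of gravitational collapse, but the equations defining it do not tell us whether regular data ever lead to it. The question is sharpest for extremal black holes, whose surface gravity vanishes. According to the \textit{third law of black hole mechanics} \cite{BCH,Is}, a non-extremal black hole cannot become extremal in finite time. Kehle and Unger \cite{KU1} disproved this for the Einstein-Maxwell equations coupled to a charged scalar field. They need the charge of the field to be large compared with its mass, and Reall \cite{Re} showed that extremal Reissner-Nordstr\"om black holes cannot form if the matter obeys a local mass-charge inequality. The vacuum equations have no parameter that could be tuned in this way.

In four dimensions, trapped surfaces were formed in vacuum by Christodoulou \cite{Ch}. Slowly rotating Kerr black holes were formed by Li-Mei \cite{LM} and by Kehle-Unger \cite{KU2}, the latter using the characteristic gluing of Aretakis-Czimek-Rodnianski \cite{ACR} and Czimek-Rodnianski \cite{CR}. The conjecture of Kehle and Unger that an extremal Kerr horizon can form was recently proved by Czimek \cite{Cz}. In dimension $D\geq5$ there is no single family to aim at. There are the Myers-Perry solutions \cite{MP}, black rings \cite{ER,PS} and Kaluza-Klein black holes \cite{Ra}, and there is no classification. The closest earlier result is numerical: Crump, Gadioux, Reall and Santos \cite{CGRS} computed five-dimensional solutions of cohomogeneity two in which an extremal Myers-Perry black hole forms. We know of no proof that an asymptotically flat extremal vacuum black hole, or an exact black ring, forms in any dimension $D\geq5$.

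Here we treat all these black holes at once, without using an explicit metric or imposing a symmetry. Our starting point is the \textit{neutralization procedure} of Besset \cite{Be}. There, a charged Klein-Gordon field is rewritten as a harmonic of a neutral wave along an extra circle. Charge and mass both come from the momentum along the circle, and the region where the charge dominates becomes an ergoregion, called a \textit{dyadoring}. We read this correspondence backwards, to find inside pure gravity the charged field that the mechanism of \cite{KU1} requires. By a theorem of Dunajski and Lucietti \cite{DL}, a rotating extremal vacuum horizon always carries a Killing field, which we use as the Kaluza-Klein direction. Their identity then forces a dyadoring to exist (Lemma \ref{dyado}). A gravitational harmonic placed there connects the extremal horizon to non-extremal data (Proposition \ref{pulse}).

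The rest of the proof is a gluing construction. It borrows backward integration along the horizon from \cite{KU1,KU2}, short pulses from \cite{Ch}, the use of oscillating shear to change conserved quantities from \cite{CR}, and paths of stable metrics from Mantoulidis-Schoen \cite{MS}. We never match derivatives transverse to the horizon. They are absorbed in a thin layer behind it, a smoothed impulsive wave in the sense of \cite{LR}, and for this reason our solutions are $\mathcal C^\infty$.

\paragraph{Plan of the paper.}
\begin{itemize}
\item \textbf{Section \ref{s2}: Null hypersurfaces.} We collect the equations and the quoted results.
\item \textbf{Section \ref{s3}: The extremal horizon as an extended spacetime.} We find the dyadoring and construct the charged pulse.
\item \textbf{Section \ref{s4}: Null gluing theory.} We connect the horizon, approximately, to any untrapped surface of smaller area.
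\item \textbf{Section \ref{s5}: Smooth gluing theory.} We make this gluing exact.
\item \textbf{Section \ref{s6}: Gravitational collapse.} We deduce the failure of the third law.
\end{itemize}

\paragraph{Statement of the main results.} The following are short forms of Theorems \ref{main} and \ref{third}. Stationary black holes are defined in Subsection \ref{bh}.

\begin{theorem}
Let $\B$ be a stationary vacuum black hole of dimension $D\geq5$, with horizon section $H$. Let $W$ be a compact domain in a vacuum initial data set, with untrapped boundary diffeomorphic to $H$ and of smaller area. Then $W$ extends to smooth complete vacuum data, with no new trapped surface, whose development is exactly $\B$ on and outside the event horizon after a finite advanced time.
\end{theorem}

\begin{theorem}
Let $\B$ be any Myers-Perry black hole of dimension $D\geq5$, for instance an extremal one, or an Emparan-Reall black ring. There are smooth complete vacuum data on $\mathbb R^{D-1}$, without trapped surfaces, whose development contains first a piece of an exact Schwarzschild horizon and later the exact event horizon and exterior of $\B$.
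\end{theorem}

We make no claim on the interior of the final black hole. Our initial hypersurface contains no trapped surface, but it does meet the black hole region.

\paragraph{Notations and conventions.} We put $n=D-2\geq3$. A \textit{surface} is a closed spacelike submanifold of codimension two, and $|S|$ is its area. Its future outgoing and ingoing null expansions are $\theta$ and $\thb$. It is \textit{untrapped} if $\theta>0>\thb$, and \textit{trapped} if both its future null expansions are negative. The operators $\nabla,\dv,\Delta$ and the curvatures $\Ric,R$ belong to the metric $\gamma$ of a surface. Symmetric tensors are identified with endomorphisms. We fix a smooth cut-off $0\le\varrho\le1$, equal to $1$ on $]-\infty,1/2]$ and to $0$ on $[3/4,+\infty[$.

\section{Null hypersurfaces}\label{s2}

Subsections \ref{eqs} and \ref{trans} describe the vacuum equations along and across a null hypersurface. Subsection \ref{quoted} lists the tools that turn null data into Cauchy data.

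\subsection{The null structure equations}\label{eqs}

Let $C=[\tau_0,\tau_1]\times H$ be a null hypersurface in a vacuum spacetime with connection $\mathbf D$. Let $L=\partial_\tau$ be its future generator, with $\mathbf D_LL=\kappa L$, and let $\Lb$ be the other null normal of the leaves, with $g(L,\Lb)=-2$. The second fundamental forms are $\chi=\frac12\partial_\tau\gamma=\sigma+\frac\theta n\gamma$ and $\chb$, and the torsion is $\zeta(X)=\frac12g(\mathbf D_XL,\Lb)$. Set
\[
V=V(\gamma,\zeta):=\tfrac12R+\dv\zeta-|\zeta|^2,\qquad P:=-\Delta+2\zeta\cdot\nabla+V.
\]
The standard structure equations read
\begin{align}
\partial_\tau\theta&=\kappa\theta-\tfrac1n\theta^2-|\sigma|^2,\label{ray}\\
(\partial_\tau+\theta)\zeta&=\dv\sigma-\tfrac{n-1}n\dd\theta-\dd\kappa,\label{dam}\\
(\partial_\tau+\theta+\kappa)\thb&=-2V,\label{cross}\\
(\partial_\tau+\kappa)\chb&=-\Ric-\mathcal L_\zeta\gamma+2\zeta\otimes\zeta+\chi\chb+\chb\chi-\tfrac12(\theta\chb+\thb\chi).\label{full}
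\end{align}
The free data are $\kappa$ and the conformal class of $\gamma$. Write $\gamma=\mathrm e^{2w}\hat\gamma$, where the volume form of $\hat\gamma$ does not depend on $\tau$. Let the \textit{lapse} $\nu>0$ solve $\partial_\tau\log\nu=\kappa$, so that $\nu^{-1}L$ is affinely parametrized. Then $\theta=n\partial_\tau w$, $\sigma=\frac12\hat\gamma^{-1}\partial_\tau\hat\gamma$, and \eqref{dam}, \eqref{cross} become
\begin{align}
\partial_\tau(\mathrm e^{nw}\zeta)&=\dv_{\hat\gamma}(\mathrm e^{nw}\sigma)-\mathrm e^{nw}\dd\big((n-1)\partial_\tau w+\kappa\big),\label{dam2}\\
\partial_\tau(-\nu\thb\,\dd A)&=2\nu V\,\dd A.\label{cross2}
\end{align}
Multiplying $L$ by a function $\nu$ replaces $\zeta$ by $\zeta-\dd\log\nu$, and
\begin{equation}\label{gauge}
\nu\,V(\gamma,\zeta-\dd\log\nu)=P\nu.
\end{equation}

We shall often take $\hat\gamma=\gamma\exp(fA)$, with $\gamma$ and a traceless symmetric $A$ independent of $\tau$, and $f$ a function. Then $\sigma=\frac12\dot fA$, where the dot is $\partial_\tau$. Since $\gamma$ and $\hat\gamma$ have the same volume form, and $\sigma$ commutes with $fA$, we have $(\dv_{\hat\gamma}\sigma-\dv_\gamma\sigma)_j=-\frac12\operatorname{tr}(\sigma\nabla_j(fA))$. Hence
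\begin{equation}\label{current}
\dv_{\hat\gamma}\sigma=\tfrac12\dv_\gamma(\dot fA)-\tfrac14|A|^2\dot f\,\dd f-\tfrac18f\dot f\,\dd|A|^2.
\end{equation}
The term $\dot f\,\dd f$ plays the role of the charge current of a scalar field.

\subsection{Transverse derivatives}\label{trans}

Let $\Cb=\{v=0\}$ be a null hypersurface with affine parameter $u$. Extend $u$ as an optical function, and let $v$ be the affine parameter along its generators, with $g(\partial_u,\partial_v)=-2$ on $\Cb$. In these Gaussian null coordinates,
\[
g=-4\,\dd u\,\dd v+G\,\dd u^2+\gamma_{ab}(\dd x^a+b^a\dd u)(\dd x^b+b^b\dd u),\qquad G=\partial_vG=b=0\ \text{ on }\Cb.
\]
Put $\gamma_j:=\partial_v^j\gamma|_{\Cb}$. We shall also use the next lemma with the two null directions exchanged.

\begin{lemma}\label{jets}
Each $\gamma_j$, $j\geq1$, solves a linear ordinary differential equation in $u$. Its coefficients are polynomials in $\gamma^{\pm1},\chb,\zeta,\gamma_1,\dots,\gamma_{j-1}$ and their derivatives along the leaves. Moreover:
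\begin{enumerate}
\item Suppose that two vacuum regions lie on opposite sides of $\Cb$ and induce the same data on it, and that their transverse data agree to infinite order at one leaf. Then their union is smooth.
\item Let a sequence of conformal metrics on $\Cb$ be bounded in $\mathcal C^1_u\mathcal C^\infty(H)$ and converge in $W^{1,1}_u\mathcal C^\infty(H)$. Suppose that the initial values of $\gamma,\thb,\zeta,\gamma_j$ converge in $\mathcal C^\infty(H)$, and that Raychaudhuri's equation has a regular solution in the limit. Then $\gamma,\thb,\zeta,\gamma_j$ converge in $\mathcal C^\infty(H)$, uniformly in $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each level set of $u$ we have \eqref{dam} and \eqref{full} with $\tau=v$ and $\kappa=0$. We also have $\partial_vb=4\zeta^\sharp$, and $\partial_v^2G$ is a combination of $R,\theta\thb,\chi\cdot\chb,|\zeta|^2$ with constant coefficients. These equations express the $v$-derivatives of $\zeta,\chb,b,G$ on $\Cb$ through $\zeta,\chb$ and the $\gamma_i$. Now differentiate $j$ times in $v$ the relation
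\[
\partial_u\gamma=2\chb+\mathcal L_b\gamma-\tfrac14G\,\partial_v\gamma .
\]
On $\Cb$, the tensor $\gamma_j$ enters the right-hand side only through the last terms of \eqref{full}, linearly and without derivatives. This proves the first assertion.

Equations \eqref{ray} and \eqref{dam} along $\Cb$ complete this to a triangular system, which determines the Taylor series of $g$ on $\Cb$. This gives 1. No $u$-derivative of $\chb$ appears in the system, so Gronwall's lemma gives 2.
\end{proof}

\subsection{From null data to Cauchy data}\label{quoted}

We use four known results, all valid in every dimension.
\begin{itemize}
\item[(T1)] \textit{Characteristic existence} \cite{Ren,Lu,CWG}. Prescribe smooth conformal metrics on two compact null hypersurfaces issuing from a surface, both to the future or both to the past. Prescribe $\gamma,\theta,\thb,\zeta$ on the surface. If Raychaudhuri's equation has regular solutions, there is a unique smooth vacuum development on a one-sided neighbourhood of the union of the two hypersurfaces.
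\item[(T2)] \textit{Cauchy stability.} If such data generate a compact double null rectangle, then so do all smooth data that are close enough in a sufficiently high $\mathcal C^k$ norm. The solutions are close in any prescribed $\mathcal C^m$ norm. This is the usual Cauchy stability, after the reduction of \cite{Ren} to a Cauchy problem.
\item[(T3)] \textit{Spacelike gluing} \cite{CD,CS}. Let $\Omega\simeq[0,1]\times H$ carry smooth vacuum data without KIDs, that is, without non-zero Killing field in the domain of dependence. Given other smooth vacuum data, close enough in a sufficiently high $\mathcal C^k$ norm, there are smooth vacuum data equal to the first near one end and to the second near the other. They are as $\mathcal C^2$-close to the first as we wish.
\item[(T4)] \textit{Invisibility of trapped surfaces} \cite{CGS}. In a globally hyperbolic vacuum spacetime, let a timelike tube issue from a Cauchy surface and be foliated by surfaces with $\theta>0$. If a surface $T$ in the Cauchy surface is enclosed by the tube and has non-positive future null expansions, then $J^+(T)$ does not meet the tube. Indeed, by Raychaudhuri's equation the first leaf to meet it would have $\theta\leq0$ at the point of contact.
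\end{itemize}

We also need two elementary operations. Let $C=\{u=0\}$ be compact and null, with $u$ optical and increasing to the future, and extend $\tau$ off $C$. Since $g^{-1}(\dd u,\dd\tau)<0$, the hypersurface $\{u=\epsilon(\tau_*-\tau)\}$ is spacelike for small $\epsilon>0$. Its leaves converge smoothly to those of $C$ as $\epsilon\to0$. We say that it \textit{follows} $C$. It lies on the past side where $\tau>\tau_*$, and on the future side where $\tau<\tau_*$.

Next, a corner between two spacelike hypersurfaces can be \textit{rounded}, by mollifying the embeddings of the leaves with respect to their parameter. The result is spacelike because the outward spacelike normals form a convex cone. The new leaves are $\mathcal C^2$-close to the corner, so strict signs of $\theta$ and $\thb$ persist.

\section{The extremal horizon as an extended spacetime}\label{s3}

We define the black holes in Subsection \ref{bh}, identify the Kaluza-Klein structure of an extremal horizon in Subsection \ref{neutr}, and use it in Subsection \ref{chp}.

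\subsection{Stationary black holes}\label{bh}

By a \textit{stationary black hole} we mean a smooth vacuum spacetime $\B$ with future null boundary $\Hor\simeq\mathbb R\times H$, where $H$ is closed and connected, with the following properties.
\begin{itemize}
\item[(B1)] $\Hor$ is generated by the flow of a Killing field, with constant surface gravity $\kappa_\B\geq0$. If $\kappa_\B=0$, the horizon \textit{rotates}: the torsion of this generator is not exact.
\item[(B2)] Each compact subset of $\Hor$ lies in the past of a complete spacelike hypersurface $\Sigma_\B$, bounded by a section of $\Hor$, with $J^+(\Sigma_\B)=D^+(\Sigma_\B)$.
\item[(B3)] Each compact subset of $\Sigma_\B$ is enclosed by a tube as in (T4), which is met by the future of every enclosed point of $\B\setminus\Hor$.
\item[(B4)] No section of $\Hor$ has $\thb\geq0$ everywhere.
\end{itemize}
Properties (B2)--(B4) are the standard ones for a regular black hole \cite{CC} with an asymptotically flat or Kaluza-Klein end. The tubes are made of large coordinate spheres. Property (B4) is the time reverse of (T4), because the horizon receives signals from the tubes. Event horizons are understood with respect to these tubes. All sections of $\Hor$ have the same metric $\gamma_0$.

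\begin{lemma}\label{sections}
There is a section of $\Hor$ whose torsion $\zeta_0$, relative to the Killing generator, satisfies $V(\gamma_0,\zeta_0)>0$ if $\kappa_\B>0$ and $V(\gamma_0,\zeta_0)=0$ if $\kappa_\B=0$. For every smooth $\vartheta<0$, there are a section and an affine generator for which
\[
(\gamma,\theta,\zeta,\thb)=(\gamma_0,0,\zeta_0,\vartheta).
\]
Finally, $\gamma_0$ is conformal to a metric of positive scalar curvature.
\end{lemma}

\begin{proof}
Translate any section by the Killing flow. The resulting data do not depend on $\tau$, so \eqref{cross} gives $\kappa_\B\thb_0=-2V_0$. An affine parameter is $\lambda=\tau$ if $\kappa_\B=0$, and $\lambda=\kappa_\B^{-1}\mathrm e^{\kappa_\B\tau}$ otherwise. Relative to $\partial_\lambda$, every section $\{\lambda=F\}$ has data $(\gamma_0,0,\zeta_0)$. Apply \eqref{cross2} and \eqref{gauge} to the foliations $\lambda=F+s\nu$. We find that the ingoing expansion of $\{\lambda=F\}$ is
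\[
\thb[F]=-2P_0F\quad\text{if }\kappa_\B>0,\qquad\qquad\thb[F]=\thb_0-2P_0F\quad\text{if }\kappa_\B=0 .
\]

Let $\kappa_\B>0$. Taking for $F$ the positive principal eigenfunction of $P_0$, we see from (B4) that the principal eigenvalue is positive. This section has $\thb<0$. Starting again from it, we get $V_0>0$. The equation $-2P_0F=\vartheta$ then has a positive solution, by the maximum principle.

Let $\kappa_\B=0$. Then $V_0=0$, and the range of $P_0$ is the orthogonal complement of a function $\Gamma>0$ with $P_0^*\Gamma=0$ (compare \cite{LL}). Some section therefore has constant $\thb$, and (B4) gives $\int\Gamma\thb_0\,\dd A<0$. Choose $c>0$ with $\int\Gamma(c\vartheta-\thb_0)\dd A=0$, solve $\thb[F]=c\vartheta$, and use the generator $c\,\partial_\lambda$.

For the last assertion we use the identity of Galloway and Schoen \cite{GS},
\[
\int\big(|\dd\psi|^2+\tfrac12R\psi^2\big)\dd A=\int\big(|\dd\psi+\psi\zeta_0|^2+V_0\psi^2\big)\dd A .
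\]
The right-hand side is positive for $\psi>0$, by (B1) in the extremal case. So $-\Delta+\frac12R$ is positive, and the conformal Laplacian is positive as well.
\end{proof}

\subsection{The neutralization procedure}\label{neutr}

Assume $\kappa_\B=0$. Equation \eqref{full} reduces to
\begin{equation}\label{nh}
\Ric=2\zeta_0\otimes\zeta_0-\mathcal L_{\zeta_0}\gamma_0 .
\end{equation}
Dunajski and Lucietti \cite{DL} proved the following for every solution of \eqref{nh} on a closed manifold with $\zeta_0$ not exact. With $\Gamma$ as above,
\[
K:=(\dd\Gamma+2\Gamma\zeta_0)^\sharp
\]
is a non-zero Killing field, $K\Gamma=0$, and $\Gamma^{-1}|K|^2-\Delta\Gamma$ is constant. Integration shows that the constant is positive. We scale $\Gamma$ so that
\begin{equation}\label{const}
\Gamma^{-1}|K|^2-\Delta\Gamma=2 .
\end{equation}
The near-horizon limit of $\B$ is then
\[
\Gamma\,(-r^2\dd v^2+2\,\dd v\,\dd r)+(\gamma_0)_{ab}(\dd x^a+K^ar\,\dd v)(\dd x^b+K^br\,\dd v).
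\]
This has the form of the extended metric of \cite{Be}, with electrostatic potential $r\,\dd v$ and with the orbits of $K$ as extra dimension. For large $N$, a wave $\mathrm e^{\mathrm iN\varphi(x)}$ behaves as a Klein-Gordon field of charge $NK\varphi$ and mass $N\Gamma^{1/2}|\dd\varphi|$. The dyadoring, where $\partial_v$ is spacelike, is the set $\{|K|^2>\Gamma\}$. For Kerr this region was noticed by Bardeen and Horowitz \cite{BH}. The next lemma shows that it is always present, with a margin.

\begin{lemma}[Charge dominates mass]\label{dyado}
There are a point $p\in H$ and a smooth function $\varphi$ such that $K\varphi=1$ and $\Gamma|\dd\varphi|^2\leq\frac12$ at $p$.
\end{lemma}

\begin{proof}
At a minimum $p$ of $\Gamma$, \eqref{const} gives $|K|^2\geq2\Gamma$. Take $\dd\varphi=K^\flat/|K|^2$ at $p$.
\end{proof}

\subsection{The charged pulse}\label{chp}

\begin{proposition}\label{pulse}
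Assume $\kappa_\B=0$. There are $T>1$ and smooth solutions of \eqref{ray}, \eqref{dam} on $[1,T]\times H$, with $(\gamma,\zeta)$ arbitrarily close to $(\gamma_0,\zeta_0)$, such that:
\begin{enumerate}
\item near $\tau=T$ we have $\sigma=0$, $\kappa=0$ and $(\gamma,\theta,\zeta)=(\gamma_0,0,\zeta_0)$;
\item $V>0$ at $\tau=1$;
\item the density $\int_1^\tau(\nu V\dd A)\,\dd\tau'$ is positive at every point of $H$, for all $\tau\in\,]1,T]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{dyado}, there is a small ball around $p$ on which $\dd\varphi\neq0$ and
\begin{equation}\label{margin}
-\tfrac3{16}+\tfrac38K\varphi-\tfrac14\Gamma|\dd\varphi|^2\geq\tfrac1{32}.
\end{equation}
Take a non-zero smooth $\psi$ supported in this ball, and a traceless symmetric $A$ with $|A|^2=2$ on it. Put
\[
f:=\psi(x)\,a(\tau)\cos\!\big(N(\varphi-\tfrac32\log\tau)\big),\qquad a(\tau):=\tau^{-1}\varrho(\tau/T),\qquad h:=fA,
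\]
and $\hat\gamma:=\gamma_0\exp(\epsilon h)$. We shall choose $T$ large, then $N$ large, then $\epsilon$ small.

\textit{Step 1: expansion.} First let $\kappa=0$, and integrate backwards from $(\gamma_0,0,\zeta_0)$ at $\tau=T$. By \eqref{ray}, \eqref{dam2} and \eqref{current}, we have $w=\epsilon^2w_2+O(\epsilon^3)$ and $\zeta=\zeta_0+\epsilon\zeta_1+\epsilon^2\zeta_2+O(\epsilon^3)$, where
\[
\zeta_1=\tfrac12\dv h,\qquad nw_2=-\tfrac12\int_\tau^T(s-\tau)\dot f^2\dd s,\qquad\zeta_2=-nw_2\zeta_0-(n-1)\dd w_2+\tfrac12\int_\tau^T\dot f\,\dd f\,\dd s .
\]
Write $P=P_0+\epsilon P_1+\epsilon^2P_2+O(\epsilon^3)$, and likewise for $V$. Below, integrals over $H$ without a displayed measure use that of $\gamma_0$.

\textit{Step 2: $P_1^*\Gamma=0$.} Linearizing $V$ and using \eqref{nh}, we get
\[
V_1=\dv\dv h-2\zeta_0\cdot\dv h-h\cdot(\tfrac12\Ric+\nabla\zeta_0-\zeta_0\otimes\zeta_0)=\dv\dv h-2\zeta_0\cdot\dv h .
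\]
Since $K$ is Killing, this says that $\Gamma V_1=\dv(\Gamma\dv h-hK)$. For any function $\phi$, we linearize the identity $\int\Gamma P\phi\,\dd A=\int\big((\dd\Gamma+2\Gamma\zeta)\cdot\dd\phi+\Gamma V\phi\big)\dd A$ and find
\[
\int\Gamma P_1\phi=\int\big((\Gamma\dv h-hK)\cdot\dd\phi+\Gamma V_1\phi\big)=0 .
\]

\textit{Step 3: the second order.} We compute $E(\tau):=\int\Gamma V_2$. This is the coefficient of $\epsilon^2$ in
\begin{equation}\label{energy}
\int\Gamma V\dd A=\int\Big(\frac{|\dd\Gamma|^2}{4\Gamma}+\frac12\Gamma R-\Gamma\Big|\zeta+\frac{\dd\Gamma}{2\Gamma}\Big|^2\Big)\dd A .
\end{equation}
The integrand on the right equals $\Gamma V-\dv(\Gamma\zeta)$, which is $\frac12\Delta\Gamma$ at $\epsilon=0$. The conformal factor therefore contributes
\[
\int w_2\Big(\frac{n-2}2-(n-1)\Big)\Delta\Gamma=-\frac n2\int w_2\Delta\Gamma .
\]
Since $2\zeta_0(K)=\Gamma^{-1}|K|^2$ and $\dv K=0$, the term $\zeta_2$ contributes
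\[
-\int\zeta_2(K)=\frac n2\int w_2\Gamma^{-1}|K|^2-\frac12\int\!\!\int_\tau^T\dot f\,Kf\,\dd s .
\]
By \eqref{const}, the two terms containing $w_2$ add up to $n\int w_2$.

It remains to find the terms quadratic in $h$. We do so up to errors $O(|h||\nabla h|+|h|^2)=O(N)$. After one integration by parts, $\frac12\Gamma R$ gives $\Gamma(-\frac18|\nabla h|^2+\frac14\nabla_lh_{ik}\nabla^kh^{il})$. The last term of \eqref{energy} gives $-\frac14\Gamma|\dv h|^2$. Both $\nabla_lh_{ik}\nabla^kh^{il}$ and $|\dv h|^2$ equal $|A\,\dd f|^2+O(N)$, so the sum is $-\frac14\Gamma|\dd f|^2+O(N)$. Altogether,
\[
E(\tau)=\int\Big(-\frac12\int_\tau^T(s-\tau)\dot f^2\dd s-\frac12\int_\tau^T\dot f\,Kf\,\dd s-\frac14\Gamma|\dd f|^2\Big)+O(N).
\]
The three terms are the loss of area, the transfer of charge and the mass term.

Insert $f$. As $\dd\varphi\neq0$, we may replace $\sin^2$ by $\frac12$ at a cost $O(N)$. This gives
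\[
E(\tau)=\frac{N^2}2\int\psi^2\Big[-\frac98\int_\tau^T(s-\tau)\frac{a^2}{s^2}\dd s+\frac34K\varphi\int_\tau^T\frac{a^2}s\dd s-\frac14\Gamma|\dd\varphi|^2a^2\Big]+O(N),
\]
uniformly in $\tau\in[1,T]$ for fixed $T$. With $a=1/s$ and $T=\infty$, the bracket would be $\tau^{-2}$ times the left-hand side of \eqref{margin}. The cut-off changes it by $O(T^{-2})$. So the bracket is at least $\frac1{32}\tau^{-2}-CT^{-2}$, and its integral over $[1,\tau]$ is at least $(\tau-1)(\frac1{32}T^{-1}-CT^{-2})$. For $T$ and then $N$ large, there is thus $c>0$ with
\begin{equation}\label{cumul}
E(1)>0,\qquad\int_1^\tau E\geq c(\tau-1)\quad\text{for }1\leq\tau\leq T.
\end{equation}

\textit{Step 4: the lapse.} Let $e(\tau):=E(\tau)/\int\Gamma$. By Step 2, we can solve on each leaf
\[
P_0\nu_1=-V_1,\qquad P_0\nu_2=e-V_2-P_1\nu_1,
\]
with $\nu_1,\nu_2$ of mean zero. These functions are smooth and vanish near $\tau=T$. Put $\nu:=1+\epsilon\nu_1+\epsilon^2\nu_2$, and solve \eqref{ray}, \eqref{dam} again with the same $\hat\gamma$ and with $\kappa=\partial_\tau\log\nu$.

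As $\kappa\theta=O(\epsilon^3)$, this changes $\gamma$ by $O(\epsilon^3)$ and $\zeta$ by $-\dd\log\nu+O(\epsilon^3)$, in every $\mathcal C^k$ norm. By \eqref{gauge}, the new solution satisfies
\[
\nu V=P\nu+O(\epsilon^3)=\epsilon^2e(\tau)+O(\epsilon^3).
\]
For small $\epsilon$, the proposition follows from \eqref{cumul}.
\end{proof}

\section{Null gluing theory}\label{s4}

In this Section we integrate \eqref{ray} and \eqref{dam} towards the past. A \textit{state} is a triple $(\gamma,\theta,\zeta)$ with $\theta\geq0$; this sign is preserved. A \textit{segment} is a solution on a compact interval with $\sigma$ and $\kappa$ vanishing near both ends, so that segments can be concatenated smoothly. Convergence of states is in $\mathcal C^\infty(H)$. Subsection \ref{elem} constructs two kinds of segments, and Subsection \ref{approx} combines them.

\subsection{Elementary segments}\label{elem}

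Embed $H$ in a Euclidean space with coordinates $x_j$. For any metric, the traceless parts of the tensors $\dd x_j\otimes\dd x_j$ have no common zero. Normalizing them gives finitely many traceless symmetric $A_i$ with $\sum_i|A_i|^2=1$.

\begin{lemma}\label{loops}
For every metric $\gamma$ and one-form $\beta$, there is a smooth loop of metrics $\hat\gamma(t)$, based at $\gamma$ and with constant volume form, such that $\oint\dv_{\hat\gamma}\sigma\,\dd t=\beta$. If $\gamma$ varies in a compact family and $\beta=O(1/m)$, then $\hat\gamma-\gamma$ and all partial integrals of $\dv_{\hat\gamma}\sigma$ can be taken $O(m^{-1/2})$.
\end{lemma}

\begin{proof}
Let $(y_1(t),y_2(t))$ be a plane loop, equal to $0$ near both ends, with $\oint y_1\dot y_2\,\dd t=\pm4$. For a function $q$ on $H$, take $\hat\gamma=\gamma\exp(fA_i)$ with $f=q\,(y_1+y_2x_j)$. The first and last terms of \eqref{current} integrate to zero, and we get
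\[
\oint\dv_{\hat\gamma}\sigma\,\dd t=\pm|A_i|^2q^2\,\dd x_j .
\]
Write $\beta=\sum_j\beta_j\,\dd x_j$ and $\beta_j=(\beta_j+c)-c$, with $c>\sup|\beta_j|$. Use $q=\sqrt{\beta_j+c}$ with the plus sign and $q=\sqrt c$ with the minus sign, and concatenate over $i$ and $j$. For the last assertion, apply this to $m\beta$ and multiply $f$ by $m^{-1/2}$.
\end{proof}

\begin{lemma}\label{moves}
Let $(\gamma,\theta,\zeta)$ be a state.
\begin{enumerate}
\item Let $(\gamma^s,\zeta^s)$, $0\le s\le1$, be a smooth path starting at $(\gamma,\zeta)$, with constant total volume. There are a diffeomorphism $\Phi$ isotopic to the identity and a sequence of segments issuing from $(\gamma,\theta,\zeta)$ whose end states converge to $\Phi^*(\gamma^1,0,\zeta^1)$. On these segments $V$ and $\gamma$ are uniformly bounded, and $V>0$ if $V>0$ along the path. If $\nu=1$ at the future end, then $\int\nu\,\dd\tau\to0$.
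\item Let $\vartheta>0$ be smooth. There are segments with $\kappa=0$ and length tending to $0$, whose end states converge to $(\gamma,\theta+\vartheta,\zeta)$. Along them, the metric and the torsion converge uniformly to $\gamma$ and $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $t$ be the parameter running towards the past. We compute $\sigma$ with respect to $t$.

1. By Moser's lemma, we may pull back the path by diffeomorphisms so that its volume form is constant. For a path of metrics $\hat\gamma(t)$ starting at $\gamma$, with this volume form, put
\[
Z(t):=\zeta+\int_0^t\dv_{\hat\gamma}\sigma\,\dd t'.
\]
Cut $[0,1]$ into $m$ equal intervals. After following $\gamma^s$ over each of them, insert a loop from Lemma \ref{loops} that brings $Z$ back exactly to $\zeta^s$. The required one-forms are $O(1/m)$. The resulting pair $(\hat\gamma,Z)$ ends at $(\gamma^1,\zeta^1)$ and stays within $O(m^{-1/2})$ of the given path. Fix $m$ so large that $V(\hat\gamma,Z)>0$ if $V>0$ on the path. Parametrize $\hat\gamma$ smoothly by $t\in[0,1]$, so that it is constant near both ends.

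Now let $\kappa$ depend on $t$ only, with $0\le\kappa\leq\varkappa$, and with $\kappa=\varkappa$ except on two end intervals of length $1/\varkappa$. Equation \eqref{ray} reads
\[
\partial_t\theta=-\kappa\theta+\tfrac1n\theta^2+|\sigma|^2,
\]
and $|\sigma|^2$ does not depend on $\varkappa$. For large $\varkappa$, Duhamel's formula and a bootstrap give
\[
\|\theta(t)\|_{\mathcal C^k}\leq C_k(\mathrm e^{-\varkappa t}+\varkappa^{-1})\qquad\text{for every }k.
\]
Hence $\theta(1)$ and $w$ are $O(1/\varkappa)$. As $\dd\kappa=0$, \eqref{dam2} gives $\zeta=Z+O(1/\varkappa)$. Finally $\nu\leq C\mathrm e^{-\varkappa t}$. Let $\varkappa\to\infty$.

2. Take $y\in\mathcal C^\infty_{\mathrm c}(]0,1[)$ with $\int\dot y^2=4$. On consecutive intervals of length $\ell$, use $\hat\gamma=\gamma\exp(\ell^{1/2}y(t/\ell)\sqrt\vartheta A_i)$, one for each $i$. Then $\int|\sigma|^2\dd t=\vartheta$ and $\int\|\sigma\|_{\mathcal C^k}\dd t=O(\ell^{1/2})$. Let $\ell\to0$ in \eqref{ray} and \eqref{dam2}.
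\end{proof}

\subsection{Approximate gluing to the horizon}\label{approx}

We identify a surface $S$ with $H$ by a fixed diffeomorphism. Let $\gamma_*$ be a metric of positive scalar curvature conformal to $\gamma_0$. The following optional condition will keep $\thb$ negative:
\begin{itemize}
\item[(P)] for some normalization of $L$, the pair $(\gamma_S,\zeta_S)$ is joined to $(\gamma_*,0)$ by a path on which $V>0$.
\end{itemize}
It is stable under perturbations of $(\gamma_S,\zeta_S)$ that are small in $\mathcal C^2\times\mathcal C^1$.

\begin{proposition}\label{null}
Let $S\simeq H$ be an untrapped surface with $|S|<|H|$, and let $\gamma^\circ(v)$ be the metrics along its outgoing null hypersurface, with $v$ affine and $S=\{v=0\}$. For every $k$ and $\epsilon>0$, there is a smooth solution of \eqref{ray}--\eqref{cross} on a cylinder $C$ with these properties.
\begin{enumerate}
\item At its future end $S_1$, it continues smoothly into the data of $\Hor$.
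\item Near its past end $S_0$ we have $\kappa=0$. After a diffeomorphism isotopic to the identity, $\thb=\thb_S$ on $S_0$, and $\zeta$ and $\partial_\tau^j\gamma$, $0\le j\leq k$, are $\epsilon$-close in $\mathcal C^k(H)$ to $\zeta_S$ and $\partial_v^j\gamma^\circ(0)$.
\item Under \textup{(P)}, with the corresponding normalization of $L$ on $S$, all leaves have $\thb<0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We build the data in four stages, going towards the past.

\textit{Stage 1: leaving the horizon.} If $\kappa_\B>0$, take the constant state $(\gamma_0,0,\zeta_0)$ on an interval, with $\sigma=0$ and $\kappa=0$. If $\kappa_\B=0$, take the solution of Proposition \ref{pulse}, and prolong it by a short interval on which $\sigma$ and $\kappa$ are cut off. In both cases we reach a state $(\gamma',\theta',\zeta')$ with $V>0$, with $\gamma'$ close to $\gamma_0$, and with volume larger than $|S|$.

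\textit{Stage 2: reducing the area.} Write $\gamma_*=\mathrm e^{2\omega}\gamma_0$. The metric $\mathrm e^{2\omega}\gamma'$ is close to $\gamma_*$, so it has positive scalar curvature. For any function $\phi$,
\[
\mathrm e^{2\phi}V(\mathrm e^{2\phi}\gamma',\zeta)=\tfrac12R-(n-1)\Delta\phi+\dv\zeta-\Big[\tfrac{(n-1)(n-2)}2|\dd\phi|^2-(n-2)\zeta\cdot\dd\phi+|\zeta|^2\Big],
\]
where the right-hand side is computed with $\gamma'$. The bracket is a non-negative quadratic form, so the right-hand side is concave in $(\phi,\zeta)$. Hence $V>0$ along the path $(\mathrm e^{2s\omega}\gamma',(1-s)\zeta')$. We continue along a straight line to $(\gamma_*,0)$, and rescale the metrics by constants to fix the volume. This does not affect the sign of $V$.

The two parts of Lemma \ref{moves} now lead, with $V>0$, as close as we wish to a state $(\gamma'',1,0)$, where $\gamma''$ is a pull-back of a constant multiple of $\gamma_*$. We continue with $\sigma=0$ and $\kappa=0$. Starting exactly from $(\gamma'',1,0)$, we would have $\gamma=(1-t/n)^2\gamma''$, $\zeta=0$ and $V>0$ for all $t<n$. By continuity, our solution reaches the volume $|S|$ while staying close to this one. We stop there.

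\textit{Stage 3: changing the shape.} Apply part 1 of Lemma \ref{moves} to a path of constant volume that ends at $(\gamma_S,\zeta_S)$. Under (P), take it with $V>0$. Then apply part 2 with $\vartheta=\theta_S$. Up to a diffeomorphism, we reach a state $(\tilde\gamma,\tilde\theta,\tilde\zeta)$ arbitrarily close to $(\gamma_S,\theta_S,\zeta_S)$.

\textit{Stage 4: the higher derivatives.} Extend $\gamma^\circ$ smoothly to both signs of $v$. Add an interval $0\leq v\leq\ell$ with $\kappa=0$ and with the conformal class of
\[
\tilde\gamma+\varrho(v/\ell)\big(\gamma^\circ(v)-\gamma^\circ(0)\big).
\]
The shear is bounded uniformly in $\ell$, so the state changes by $O(\ell)$. At $v=0$, the derivatives of the conformal class are close to those of $\gamma^\circ$. By \eqref{ray}, so are the derivatives of $\gamma$.

We now set $\thb=\thb_S$ on $S_0=\{v=0\}$ and integrate \eqref{cross2} towards the future. Stage 2 has $V>0$. On Stage 1, the integral of $\nu V\dd A$ from its past end up to any later leaf is positive. Under (P), Stages 3 and 4 have $V>0$ too, so $\thb<0$ on all leaves. Without (P), Lemma \ref{moves} and the choice of $\ell$ make the contribution of Stages 3 and 4 to $\int\nu V\dd A$ as small as we wish, while Stages 1 and 2 stay fixed.

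In both cases $\thb<0$ on the last leaf $S_1$. By Lemma \ref{sections}, its data are exactly those of a section of $\Hor$. Near $S_1$ we have $\sigma=0$ and $\theta=\kappa=0$, so the data continue smoothly into $\Hor$.
\end{proof}

\section{Smooth gluing theory}\label{s5}

We state the gluing theorem in Subsection \ref{res}, remove the obstruction coming from Killing fields in Subsection \ref{kill}, and give the proof in Subsection \ref{proofmain}.

\subsection{The gluing result}\label{res}

\begin{theorem}[Gluing to a stationary black hole]\label{main}
Let $\B$ be a stationary black hole of dimension $n+2\geq5$. Let $W$ be a compact domain in the interior of a smooth vacuum initial data set. Suppose that $S=\partial W$ is untrapped, that it is identified with $H$ by a diffeomorphism, and that $|S|<|H|$. Then there is a smooth complete vacuum initial data set
\[
\Sigma=W\cup Z\cup\Sigma',\qquad Z\simeq[0,1]\times H,
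\]
with the following properties.
\begin{enumerate}
\item $\Sigma'$ is a spacelike hypersurface of $\B\setminus\Hor$. It agrees with some $\Sigma_\B$ outside a neighbourhood of $\Hor$, which can be taken arbitrarily small.
\item The maximal development of $\Sigma$ contains the region $J^+(\Sigma_\B)$ of $\B$, and the corresponding part of $\Hor$ lies on its event horizon.
\item Every trapped surface in $\Sigma$ is contained in $W$.
\item If $S$ satisfies \textup{(P)}, then $Z$ is foliated by surfaces with $\thb<0$.
\end{enumerate}
\end{theorem}

\subsection{Removal of the Killing fields}\label{kill}

Generic vacuum data have no KIDs \cite{BCS}. We need a version of this fact that leaves $W$ untouched.

\begin{lemma}\label{nokid}
There is a smooth vacuum spacetime $\mathcal N$ containing $W$, and in it a spacelike cylinder $Z^\circ$ from $S$ to a surface $S^\circ$, with the following properties. The outgoing null hypersurface $C^\circ$ through $S^\circ$ bounds $\math\mathcal N$ in the past. The cylinder $Z^\circ$ is foliated by untrapped surfaces. Every collar of $S^\circ$ in $Z^\circ$ contains in its interior a compact annulus without KIDs. The metric and torsion of $S^\circ$ can be taken arbitrarily close to those of $S$ in $\mathcal C^2\times\mathcal C^1$.
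\end{lemma}

\begin{proof}
Take a surface slightly outside $S$ in the given data set. Let $C^\circ$ be a short piece of its future outgoing null hypersurface, and $S^\circ$ an interior leaf.

For a Killing field $X$, the pair $(X,\Xi)=(X,\mathbf DX)$ is parallel for the Killing connection, in which $\mathbf D_YX=\Xi(Y)$ and $\mathbf D_Y\Xi$ is the curvature contracted with $X$ and $Y$. Let $\mathfrak k$ be the finite-dimensional space of parallel sections along $S^\circ$. Suppose that an element of $\mathfrak k$ has $X=0$ on an open subset of $S^\circ$. There, $\Xi$ annihilates the tangent vectors. Differentiating, we see that it also annihilates the mean curvature vector, which is non-zero. So $\Xi=0$, and the element is zero.

The null vectors transverse to $C^\circ$ span the tangent space. By induction on the dimension, we can therefore find distinct points $p_i\in S^\circ$ and transverse null vectors $\Lb_i$ at $p_i$ such that only the zero element of $\mathfrak k$ satisfies $g(X(p_i),\Lb_i)=0$ for all $i$.

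Near the generator through $p_i$, choose an affine parameter $v$ that vanishes at $p_i$ and whose level set there is orthogonal to $\Lb_i$. Multiply the conformal metric by
\[
\exp\big(N^{-5/2}y(Nv)B_i\big).
\]
Here $y\in\mathcal C^\infty_{\mathrm c}(\mathbb R)$ equals $s^3$ near $s=0$, and $B_i$ is traceless symmetric, supported near this generator and non-zero at $p_i$. Solve towards the future by (T1), leaving the ingoing data unchanged.

As $N\to\infty$, the data converge with two derivatives in $v$ and any number along the leaves. Use the equations of Lemma \ref{jets} along $C^\circ$, and their first derivatives in $v$. They show that all derivatives of order at most three of the spacetime metric converge on $C^\circ$, except $\partial_v^3\gamma$. The latter is of size $N^{1/2}$ at $p_i$. For a Killing field, the $(v,a,v,b)$ component of $\mathcal L_X\mathrm{Riem}=0$ then gives
\[
|g(X,\Lb_i)|\leq CN^{-1/2}(|X|+|\mathbf DX|)\qquad\text{at }p_i .
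\]
Suppose that non-zero Killing fields existed up to $S^\circ$ for a sequence $N\to\infty$. The Killing connections along $S^\circ$ converge. After normalization, we would obtain in the limit a non-zero element of $\mathfrak k$ with $g(X(p_i),\Lb_i)=0$ for all $i$, which is impossible. Fix $N$ large.

To obtain $Z^\circ$, move outwards from $S$ in the given data, round a corner, and follow $C^\circ$ on its future side up to $S^\circ$. A KID on an open collar of $S^\circ$ gives a Killing field whose one-jet extends to $S^\circ$ by parallel transport, so it vanishes. The spaces of KIDs on compact annuli exhausting the collar are finite-dimensional and decreasing. One of them is therefore trivial.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofmain}

\paragraph{The reference region.} Apply Lemma \ref{nokid}, keeping $|S^\circ|<|H|$, and keeping (P) if it holds. In $\mathcal N$, take a small double null rectangle $[0,u_1]\times[-v_1,0]\times H$ with $S^\circ=\{u=v=0\}$ and $C^\circ=\{u=0\}$. We take $u$ affine on $\{v=0\}$, and $u_1$ so small that the leaves of $\{v=0\}$ are untrapped.

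Fix an annulus $\Omega\subset Z^\circ$ without KIDs in the interior of the rectangle. For a small $\eta>0$, bend $Z^\circ$ slightly beyond $\Omega$ so that it ends at the leaf $(u,v)=(\eta,0)$. It remains spacelike, with untrapped leaves. These choices are fixed from now on.

\paragraph{The exterior.} Apply Proposition \ref{null} to $S^\circ$, with $k$ large and $\epsilon$ small, to be determined by (T2) and (T3). Prolong $C$ slightly to the past of $S_0$. Solve towards the past by (T1), from $C$ and from the past ingoing null hypersurface of $S_1$ in $\B$. We obtain a strip $U^-$ on the past side of $C$, which is attached smoothly to $\B$ by Lemma \ref{jets}.

Let $\gamma^-(u)$, $u\leq0$, be the metrics on the affinely parametrized ingoing null hypersurface through $S_0$ in $U^-$. Extend them smoothly to $u>0$. We have no control on their derivatives in $u$.

\paragraph{The thin layer.} Let $\gamma^{\mathcal N}(u)$ be the metrics on $\{v=0\}\subset\mathcal N$, and put
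\[
\gamma^+(u):=\gamma^{\mathcal N}(u)+\gamma^-(0)-\gamma^{\mathcal N}(0).
\]
This is $\epsilon$-close to $\gamma^{\mathcal N}$. Continue the ingoing null hypersurface of $S_0$ up to $u=u_1$, with the conformal class of
\[
\gamma^++\varrho(u/\delta)(\gamma^--\gamma^+),
\]
and call it $\Cb$. Since $\gamma^--\gamma^+$ vanishes at $u=0$, these metrics converge to $\gamma^+$ as $\delta\to0$, in the sense of part 2 of Lemma \ref{jets}. On $S_0$, the quantities $\gamma,\thb,\zeta$ and $\gamma_j$, $j\leq k$, are $\epsilon$-close to those of $S^\circ$.

Choose $\delta<\eta$ small, after $C$ has been fixed. By Lemma \ref{jets}, Raychaudhuri's equation has a regular solution on $\Cb$. Moreover, any prescribed finite number of the quantities $\gamma,\thb,\zeta,\gamma_j$ stay as close as we wish to those of $\mathcal N$ for $0\leq u\leq u_1$, provided that $k$ is large and $\epsilon$ is small. In particular, the leaves of $\Cb$ are untrapped.

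Solve towards the future by (T1), from $\Cb$ and $C\cup\Hor$. This gives a region $U^+$, which is attached smoothly to $U^-\cup\B$ by Lemma \ref{jets}.

\paragraph{The interior.} By Borel's lemma, the conformal data of $U^+$ on $\{u=u_1\}$ extend smoothly to $-v_1\leq v\leq0$. We can take the extension close to the data of $\mathcal N$ in the norm required by (T2), because sufficiently many of the $\gamma_j$ are close.

Solve towards the past, from this hypersurface and from $\Cb$, including a short part of the latter with $u<0$. By (T1) and Lemma \ref{jets}, we obtain a smooth spacetime on both sides of $\Cb$. By (T2), it contains the rectangle $[\eta,u_1]\times[-v_1,0]\times H$, on which it is close to $\mathcal N$. The part of $Z^\circ$ from $\Omega$ outwards thus has a counterpart in the new spacetime, with nearby data and untrapped leaves. By (T3), we can glue the data of $\mathcal N$ on the inner side of $\Omega$ to the new data on the outer side. The leaves remain untrapped.

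\paragraph{The Cauchy surface.} We have now continued $W$ up to the leaf $u=\eta$ of $\Cb$. Just before reaching this leaf, we turn and follow $\Cb$ on its past side down to $S_0$. From $S_0$ we follow $C\cup\Hor$ on its past side, until we meet a hypersurface $\Sigma_\B$ whose boundary is later than $S_1$. We then continue along $\Sigma_\B$. Rounding the three corners gives $\Sigma$.

Let $Z$ end just after $\Sigma$ enters $\B$. This proves 1. The leaves of $Z$ are untrapped from $S$ until just beyond $C\cap\Sigma$. Under (P), the remaining leaves have $\thb<0$ by Proposition \ref{null}, which proves 4.

\paragraph{Causal properties.} Let $\mathcal D$ be the part of $U^-\cup\B$ in the future of $\Sigma$. Its future boundary is the null hypersurface $C\cup\Hor$, which past-directed causal curves cannot cross from $\mathcal D$. By (B2), such a curve either reaches $\Sigma$ along $\Sigma_\B$, or enters the compact strip between $\Sigma$ and $C\cup\Hor$. The function defining $\Sigma$ in this strip is a time function, so the curve reaches $\Sigma$ in this case too. The same holds in a thin neighbourhood of $C\cup\Hor$ in $U^+$. Hence $\mathcal D$ and its future boundary lie in the maximal development.

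Each point of $\mathcal D\setminus(C\cup\Hor)$ can signal to $\B\setminus\Hor$ along an outgoing null hypersurface, and then to the tubes of (B3). On the other hand, no future-directed causal curve enters $\mathcal D$ through its future boundary. So $C\cup\Hor$ is the event horizon, which proves 2.

Finally, let $T\subset\Sigma$ be trapped. By (T4), $T$ does not meet the part of $\Sigma$ outside the event horizon. If $T\not\subset W$, it therefore touches from inside an outermost leaf of $Z$, and this leaf is untrapped. At the point of contact, the outgoing expansion of $T$ is at least that of the leaf, hence positive. This contradiction proves 3. \qed

\section{Gravitational collapse}\label{s6}

Subsection \ref{law} proves the failure of the third law, and Subsection \ref{ex} applies it to the classical families.

\subsection{Failure of the third law}\label{law}

\begin{theorem}\label{third}
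Let $\B$ be a stationary black hole of dimension $n+2\geq5$. Suppose that $H$ is diffeomorphic to the boundary of a compact domain $W_0\subset\mathbb R^{n+1}$, and that this boundary has positive mean curvature. Then there are smooth complete vacuum data on $W_0\cup\Sigma_\B$, without trapped surfaces, whose maximal development contains:
\begin{enumerate}
\item a piece of the horizon of a Schwarzschild-Tangherlini black hole, together with a one-sided neighbourhood in its exterior;
\item at a later advanced time, the region $J^+(\Sigma_\B)$ of $\B$, with $\Hor$ as event horizon.
\end{enumerate}
If $W_0$ is a round ball, the area of the horizon in 1 can be any number in $]0,|H|[$.
\end{theorem}

\begin{proof}
First apply Theorem \ref{main} to a small flat ball and a Schwarzschild-Tangherlini black hole. Choose $\Sigma_\B$ spherically symmetric, and static far out. Flat data contain no trapped surface. We thus obtain data $\Sigma_0\simeq\mathbb R^{n+1}$ without trapped surfaces, whose development contains the exact Schwarzschild horizon at late times.

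Scale $W_0$ so that $|\partial W_0|<|H|$, and place the origin in its interior. Now scale $\Sigma_0$ down. In isotropic coordinates, its data converge smoothly to the flat ones near $\partial W_0$. At a small enough scale, $\partial W_0$ is therefore untrapped and has area less than $|H|$. The domain $W\subset\Sigma_0$ that it bounds then has a piece of the exact Schwarzschild horizon in $D^+(W)$.

Apply Theorem \ref{main} to $W$ and $\B$. The resulting data contain no trapped surface, because $W$ contains none. The Schwarzschild piece lies in $D^+(W)$, hence before the ingoing light front from $\partial W$, whereas $J^+(\Sigma_\B)$ lies after that front.

If $W_0$ is a round ball, choose instead any Schwarzschild horizon of area less than $|H|$. Take for $\partial W$ a round sphere of $\Sigma_0$ just outside this horizon, as allowed by part 1 of Theorem \ref{main}. It is untrapped and has area less than $|H|$. The set $D^+(W)$ contains the piece of exact horizon that $\Sigma_0$ follows, and we conclude as before.
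\end{proof}

\subsection{Examples}\label{ex}

\paragraph{Myers-Perry black holes.} Here $W_0$ is a round ball and $\Sigma\simeq\mathbb R^{D-1}$. An extremal horizon rotates, since its Komar angular momenta are multiples of the integrals of $\zeta_0$ against the rotation fields, and these do not all vanish. Theorem \ref{third} thus shows that, in every dimension $D\geq5$, a Schwarzschild black hole can become any extremal Myers-Perry black hole of larger area in finite time.

Condition (P) also holds. Decreasing the rotation parameters at fixed horizon radius increases the surface gravity, and joins $\gamma_0$ to a round metric through horizon metrics. By Lemma \ref{sections}, all of these are conformal to metrics of positive scalar curvature. The conformal factors can be chosen continuously, using the first eigenfunction of the conformal Laplacian. So both gluing regions are foliated by surfaces with $\thb<0$.

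\paragraph{Black rings.} For the Emparan-Reall ring, whose global structure is described in \cite{CCo}, take for $W_0$ a thin tube $\mathbb S^1\times\mathbb B^3$ around a circle in $\mathbb R^4$. With the natural identification of the boundaries, $\Sigma\simeq\mathbb R^4$. A spherical black hole is then succeeded by an exact black ring.

The boundary of the tube has positive scalar curvature and zero torsion. Metrics of positive scalar curvature on a closed orientable three-manifold form a connected space \cite{BK}, so (P) holds. The same argument applies to the extremal doubly spinning rings \cite{PS}, provided that their exteriors have the causal properties (B2)--(B4), which we have not checked.

\paragraph{Kaluza-Klein black holes.} The extremal Reissner-Nordstr\"om metric with equal electric and magnetic charges lifts to a five-dimensional vacuum black hole on a circle bundle \cite{Ra}. For unit monopole number its horizon is $\mathbb S^3$. This horizon rotates in the sense of (B1), since the electric charge is the angular momentum along the fibre. By Theorem \ref{third}, it forms in finite time. This is a neutralized version of the theorem of Kehle and Unger: gravitational waves along the circle do the work of the charged scalar field.

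\end{document}
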